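\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{strategy}[theorem]{Strategy}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\WW}{\mathbb W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
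\DeclareMathOperator{\spe}{sp}

\begin{document}
\title[Lang--Vojta for duals of complete intersections]{Towards Lang--Vojta: duals of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14G05; Secondary: 11J87, 14D07, 14M10}
\keywords{Lang--Vojta conjecture, integral points, dual varieties, complete intersections, pole order filtration}

\begin{abstract}
We show that the complement of the dual variety of a nondegenerate smooth complete intersection, of any positive dimension and codimension, has finitely many $S$-integral points over every number field. Quadrics are the only exception. The main tool is a Hodge-theoretic finiteness criterion for the smooth members of an ample linear system on a smooth projective variety. In dimension one the criterion gives the theorem of Chen, Garcia-Fritz, Mathur and Pasten on duals of curves of positive genus. In higher dimension it also applies to Fano varieties.
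\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Lang--Vojta conjecture}

Lang and Vojta predict that the integral points of a variety of log general type over a number field are never Zariski dense \cite{Vo}. When all subvarieties are of log general type, one therefore expects finitely many integral points over every ring of $S$-integers. A variety with this finiteness property is called \emph{arithmetically hyperbolic}. For complements of hypersurfaces in projective space, most known results need the hypersurface to have many components.

Chen, Garcia-Fritz, Mathur and Pasten \cite{CGMP} found a natural supply of irreducible examples. For $X\subset\PP^N$, let $X^*\subset\check\PP^N$ be the \emph{dual variety}, the closure of the set of hyperplanes tangent to $X$ at a smooth point. Their main theorem says that $\check\PP^N\setminus C^*$ is arithmetically hyperbolic when $C$ is a nondegenerate curve of geometric genus at least $1$ with unramified normalization. For a smooth plane curve they deduce that arithmetic hyperbolicity holds exactly in degree at least $3$.

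Their proof rests on finiteness theorems for moduli of marked curves. In higher dimension the corresponding input would be the Shafarevich conjecture for the hyperplane sections, which is open even for complete intersections \cite{JL}. We proceed without it.

\subsection{Arithmetic results}

Fix a number field $k\subset\CC$. Our main result extends the classification for plane curves to every dimension and codimension.

\begin{theorem}[see Theorem \ref{thm:ci}]\label{thm:A}
Let $X\subsetneq\PP^N$ be a smooth complete intersection of positive dimension over $k$ that lies in no hyperplane. Then $\check\PP^N\setminus X^*$ is arithmetically hyperbolic if and only if $X$ is not a quadric.
\end{theorem}

In other words, if $\deg X\ge3$, then only finitely many hyperplane sections of $X$ have good reduction outside a given finite set of primes. No genericity is assumed, and the degrees may be small compared with the dimension.

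\begin{example}
For $2\le r<N$, let $X\subset\PP^N$ be given by
\[
\sum_{i=0}^N (i+1)^j\,x_i^2=0,\qquad 0\le j<r .
\]
This variety is smooth, and it is Fano when $N\ge 2r$. Its dual consists of the points $[f(1)x_0:\dots:f(N+1)x_N]$, where $x\in X$ and $f$ is a nonzero polynomial of degree less than $r$. It is a geometrically irreducible hypersurface of degree $2^r\binom{N-1}{r-1}$, and its complement is arithmetically hyperbolic.
\end{example}

We can also cut by hypersurfaces of higher degree.

\begin{theorem}[see Theorem \ref{thm:ci}]\label{thm:B}
Let $X$ be as in Theorem \ref{thm:A} and not a quadric, and let $d$ be the largest degree of its equations. Let $e\ge1$, and if $X$ is Fano assume $e\le\max(1,d-2)$. Then the variety of smooth members of $|\cO_X(e)|$ is arithmetically hyperbolic.
\end{theorem}

The main step is a criterion valid on any smooth projective $n$-fold $X$. For an effective ample divisor $D$ put
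\[
T(D)=\ker\bigl(H^n(X,\QQ)\to H^n(D,\QQ)\bigr).
\]
We call $D$ \emph{stationary} if $T(D)$ remains a Hodge substructure under every first-order deformation of the pair $(X,D)$, including those that smooth the singularities of $D$ (Definition \ref{def:stationary}).

\begin{theorem}[see Theorem \ref{thm:criterion}]\label{thm:C}
Let $X$ be a smooth projective variety of dimension $n\ge1$ over $k$, and let $\Lambda$ be a linear system of ample divisors on $X$. Suppose that some nonzero class in $H^n(X,\CC)$ restricts to zero on every stationary member of $\Lambda_\CC$. Then the variety of smooth members of $\Lambda$ is arithmetically hyperbolic.
\end{theorem}

For $n=1$ the hypothesis says that $X$ has positive genus, and we recover the main theorem of \cite{CGMP} (Remark \ref{rem:forms}). The restriction to stationary members is what makes the criterion usable for Fano varieties. On the Fermat cubic threefold, for instance, no nonzero class in $H^3$ vanishes on all the hyperplane sections that are cones. These cones turn out not to be stationary.

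One expects Theorem \ref{thm:B} to hold for all $e$ in the Fano case too, but we do not prove this. The criterion also says nothing when $X$ has no primitive middle cohomology, so it does not reach the Shafarevich conjecture for hypersurfaces in $\PP^n$.

\subsection{Splitting the boundary}

Here is an outline of the proof of Theorem \ref{thm:C}.

\begin{strategy}
Suppose that a positive-dimensional family $Y$ of smooth members $D_y$ has dense integral points. Compactify $Y$ by a normal crossings divisor.
\begin{enumerate}
\item To each boundary component $E$ attach the space of $n$-cycles on $X\setminus D_y$ that persist when $D_y$ degenerates along $E$. If this space has an infinite monodromy orbit, then $E$ breaks into arbitrarily many pieces in \'etale covers of $Y$. By the Subspace Theorem, the height of the integral points with respect to $E$ is then negligible.
\item If the orbit is finite, then the Hodge and pole order filtrations agree on the complement of the limit divisor, and this forces the divisor to be stationary. The hypothesis now yields cycles that persist along all such components at once.
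\item Periods over these cycles have poles only along the components in (1). It follows that the sum of those components is big, which contradicts (1).
\end{enumerate}
\end{strategy}

To check the hypothesis for a Fano complete intersection, we use the projector that a stationary divisor defines on the primitive cohomology. It commutes with multiplication in the Jacobian ring, and we show that it is therefore a scalar on a fixed nonzero subspace.

\subsection{Previous work}

The closest results, and the sources of our methods, are as follows.

\begin{enumerate}
\item For curves, Theorems \ref{thm:A}--\ref{thm:C} follow from \cite{CGMP}. That paper also supplies the idea of studying dual varieties through the degenerations of hyperplane sections.

\item The Shafarevich conjecture is known for complete intersections of Hodge level at most one \cite{JL}, and for polarized K3 surfaces and cubic fourfolds \cite{An}. For a few multidegrees this bounds the number of isomorphism classes of sections in Theorem \ref{thm:A}. Our theorem counts the hyperplanes themselves, including those in isotrivial families.

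\item Lawrence and Venkatesh \cite{LV} prove non-density for hypersurfaces of large dimension and degree with good reduction. Lawrence and Sawin \cite{LS} prove finiteness for ample divisors in abelian varieties of dimension at least four. Both use $p$-adic period maps and big monodromy. We use neither.

\item Step (1) adapts the Corvaja--Zannier proof of Siegel's theorem \cite{CZ} and its higher-dimensional forms \cite{Le,Au,RV}. Covers that split an irreducible boundary are used by Faltings \cite{Fa02} and by Achenjang and Morrow \cite{AM}.

\item The passage to determinants in Proposition \ref{prop:degen} comes from Deligne's proof of semisimplicity \cite{De}. The comparison of the Hodge and pole order filtrations goes back to \cite{DD,Sa}. Jacobian rings of complete intersections are studied in \cite{Te,Ko}, and Proposition \ref{prop:scalar} is a variant of Donagi's symmetrizer lemma, proved by the Koszul method of \cite{DG}.
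\end{enumerate}

\subsection{Conventions}

Varieties are geometrically integral. Topological and Hodge-theoretic notions refer to complex points. Cohomology has rational coefficients, extended to $\CC$ when the context requires it. We use Deligne's mixed Hodge theory for pairs of varieties \cite{De} freely. Members of a linear system are regarded as schemes, so smooth members are reduced.

\section{Preliminaries}

\subsection{Integral points}

Let $Y$ be a quasi-projective variety over $k$, and let $S$ be a finite set of places containing the archimedean ones. A \emph{set of integral points} is a subset of $Y(k)$ whose elements extend to $\cO_{k,S}$-points of a single finite type model of $Y$. We call $Y$ \emph{arithmetically hyperbolic} if all such sets are finite, for every $S$ and over every finite extension of $k$.

We enlarge $k$ and $S$ whenever convenient. With this understanding, a set $\Sigma$ of integral points has the following standard properties \cite{Vo}.

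\begin{enumerate}
\item[(I1)] If $E$ is an effective Cartier divisor in the boundary of a projective compactification of $Y$, then $h_E=\sum_{v\in S}\lambda_{E,v}+O(1)$ on $\Sigma$. Here $h_E$ is a height and the $\lambda_{E,v}$ are Weil functions.
\item[(I2)] (Chevalley--Weil) $\Sigma$ lifts to a set of integral points on any finite \'etale cover of $Y$.
\item[(I3)] If $Y'\to Y$ is proper, the $k$-points of $Y'$ above $\Sigma$ form a set of integral points.
\end{enumerate}

We use the Subspace Theorem \cite[Thm.~7.2.2]{BG} in the following form.

\begin{theorem}[Schmidt, Schlickewei]\label{thm:subspace}
Let $\mathcal B_1,\dots,\mathcal B_q$ be bases of the space of linear forms on $\PP^{M-1}_k$. For all $k$-points $P$ outside a finite union of hyperplanes,
\[
\sum_{v\in S}\max_j\sum_{f\in\mathcal B_j}\lambda_{f,v}(P)\le (M+1)h(P)+O(1).
\]
\end{theorem}

\subsection{The complement of an ample divisor}

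Let $X$ be a smooth complex projective variety of dimension $n\ge1$. Let $L$ be an ample line bundle and $D$ the divisor of a nonzero section $s$ of $L$. Put
\[
H(D)=H^n(X,D)=H^n_c(X\setminus D)\cong H_n(X\setminus D).
\]
This mixed Hodge structure is dual to $H^n(X\setminus D)(n)$. Its image in $H^n(X)$ is $T(D)$. The latter lies in the primitive cohomology $H^n_\prim(X)$, because $c_1(L)$ vanishes on $X\setminus D$. By Poincar\'e duality, its orthogonal complement in $H^n(X)$ is
\[
T(D)^\perp=\ker\bigl(H^n(X)\to H^n(X\setminus D)\bigr).
\]

\begin{definition}\label{def:stationary}
A first-order deformation of $(X,D)$ is a flat deformation $X_\epsilon$ of $X$ over $\CC[\epsilon]$, $\epsilon^2=0$, with a relative effective Cartier divisor $D_\epsilon$ extending $D$. The Kodaira--Spencer class $\theta\in H^1(X,T_X)$ of $X_\epsilon$ maps $H^{p,q}(X)$ to $H^{p-1,q+1}(X)$ by contraction. We call $D$ \emph{stationary} if every such $\theta$ preserves $T(D)_\CC$.
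\end{definition}

Since $\theta$ is skew-adjoint for the cup product, it is equivalent to ask that $\theta$ preserve $T(D)^\perp_\CC$.

For $p\ge0$ consider the complex
\[
\cP^p=\bigl[\Omega_X^p(D)\to\Omega_X^{p+1}(2D)\to\dots\to\Omega_X^n((n-p+1)D)\bigr]
\]
in degrees $p,\dots,n$. The image $P^p$ of $\HH^n(\cP^p)$ in $H^n(X\setminus D,\CC)$ defines the \emph{pole order filtration}. For smooth $D$ it equals the Hodge filtration $F^p$, by Griffiths and Deligne.

For arbitrary $D$ we need the following result of Saito: there is a subcomplex $\mathcal F^p$, with $\Omega_X^{\ge p}\subset\mathcal F^p\subset\cP^p$, such that $\HH^n(\mathcal F^p)$ maps isomorphically onto $F^pH^n(X\setminus D)$. It is given by the Hodge filtration on the de Rham complex of $\cO_X(*D)$; see \cite[Prop.~0.9]{Sa} and \cite[\S\S7, 9]{MP}. These references take $D$ reduced, but multiplicities only enlarge $\cP^p$.

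\begin{lemma}\label{lem:pole}
We have $F^p\subset P^p$ on $H^n(X\setminus D)$. Every $\zeta\in F^pH^n(X)\cap T(D)^\perp_\CC$ maps to zero in $\HH^n(\cP^p)$. If moreover $\zeta$ has type $(p,q)$, then $s\zeta=0$ in $H^q(X,\Omega_X^p\otimes L)$.
\end{lemma}

\begin{proof}
The first claim is immediate from Saito's result. A class $\zeta\in\HH^n(\Omega_X^{\ge p})$ that vanishes on $X\setminus D$ is already zero in $\HH^n(\mathcal F^p)$, which gives the second. For the third, project $\cP^p$ to its first term.
\end{proof}

\section{Boundary divisors that split in \'etale covers}

Let $\bar Y$ be a smooth projective variety of dimension $m\ge1$ over $k$, and let $Y$ be the complement of a simple normal crossings divisor with geometrically irreducible components. For a finite \'etale cover $Y'\to Y$, we write $\pi\colon\bar Y'\to\bar Y$ for the normalization of $\bar Y$ in $Y'$. Every such cover over $\CC$ descends to a number field.

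\begin{definition}
A boundary component $E$ \emph{splits} if there are connected finite \'etale Galois covers $Y'\to Y_\CC$ for which $\pi^{-1}(E)$ has arbitrarily many irreducible components.
\end{definition}

\begin{proposition}\label{prop:dioph}
If some sum $G$ of split boundary components is big, then no set $\Sigma$ of integral points of $Y$ is Zariski dense.
\end{proposition}

\begin{proof}
Choose a very ample divisor $A$ such that $A+E$ is very ample for every boundary component $E$. Fix a split component $E$ and an integer $t\ge1$. We claim that
\begin{equation}\label{eq:small}
h_E\le \frac4t\,h_A+O(1)
\end{equation}
on $\Sigma$, outside a proper closed subset. This suffices. Indeed, as $G$ is big, there is a constant $c$ with $h_A\le c\,h_G+O(1)$ outside a proper closed subset. Taking $t$ large then bounds $h_A$ on $\Sigma$ outside a proper closed subset, and Northcott's theorem applies.

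Take a Galois cover, of degree $\delta$ say, for which $\pi^{-1}(E)$ has
\[
q>2mt(1+t)^{m-1}\,\frac{A^{m-1}\cdot E}{A^m}
\]
components. Locally in the analytic topology, $\bar Y'$ is dominated by a cover obtained by extracting roots of the boundary coordinates. Hence $\pi^{-1}(E)$ is locally irreducible. Therefore $\pi^*E=E_1+\dots+E_q$, where the $E_j$ are pairwise disjoint effective Cartier divisors, permuted transitively by the Galois group.

Let $b$ be a large integer and put $\mathcal A=\cO(b\pi^*A)$. For $0\le i<tb$, the divisor
\[
(1+t)bA-(bA-iE)=(tb-i)A+i(A+E)
\]
has a section that does not vanish identically on $E$. Its pullback is a nonzerodivisor on the scheme $\pi^*E$, because $\bar Y'$ is normal. Using the Galois symmetry and then filtering by order of vanishing, we get
\begin{align*}
h^0(tbE_j,\mathcal A)&=\frac1q\,h^0(tb\,\pi^*E,\mathcal A)
\le\frac1q\sum_{i=0}^{tb-1}h^0\bigl(\pi^*E,\pi^*(bA-iE)\bigr)\\
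&\le\frac{tb}q\,h^0\bigl(\pi^*E,(1+t)b\,\pi^*A\bigr)
\sim\frac{t(1+t)^{m-1}}{q}\cdot\frac{\delta\,(A^{m-1}\cdot E)}{(m-1)!}\,b^m .
\end{align*}
On the other hand $M=h^0(\bar Y',\mathcal A)\sim\delta A^mb^m/m!$. By the choice of $q$, we can fix $b$ such that $\mathcal A$ is very ample and, for each $j$, the space $H^0(\mathcal A)$ has a basis $\mathcal B_j$ at least half of whose elements vanish on $tbE_j$.

Lift $\Sigma$ to $Y'$ by (I2). Since the $E_j$ are disjoint, $\max_j\lambda_{E_j,v}=\lambda_{E,v}\circ\pi+O(1)$. Theorem \ref{thm:subspace} gives
\[
\frac M2\,tb\sum_{v\in S}\lambda_{E,v}\le (M+1)\,b\,h_A+O(1)
\]
on $\Sigma$, outside the image of finitely many hyperplane sections of $\bar Y'$. Together with (I1) this proves \eqref{eq:small}.
\end{proof}

\section{One-parameter degenerations of ample divisors}\label{sec:degen}

In this section we work over $\CC$. Let $X$ and $L$ be as above, let $V\subset H^0(X,L)$ be a subspace, and let $\Lambda$ be the corresponding linear system. For a point $y$ of any variety mapping to $\Lambda$, we write $D_y$ for the associated divisor.

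Let $\mathcal D$ be the universal divisor and $f\colon (X\times\Lambda)\setminus\mathcal D\to\Lambda$ the projection. The constructible sheaf $\cH=R^nf_!\QQ$ has stalks $H(D_z)$, and it is a local system on the open set $U$ of smooth members. We denote its pullbacks by $\cH$ as well.

Choose cycles on $X\setminus D_z$ representing a basis of $H(D_z)$. They avoid $D_y$ for all $y$ near $z$, and so define a map
\[
\spe\colon H(D_z)\to H(D_y).
\]
This is the specialization map of $\cH$, and it commutes with the maps to $H^n(X)$.

\begin{lemma}\label{lem:injective}
The map $\spe$ is injective for $y$ close to $z$.
\end{lemma}

\begin{proof}
Since $X\setminus D_z$ is affine, its $n$th cohomology is spanned by forms $\sigma/s_z^a$ with $\sigma\in H^0(\omega_X\otimes L^a)$. The periods of $\sigma/s_y^a$ over the chosen cycles are continuous in $y$. Hence the period matrix keeps full rank near $z$.
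\end{proof}

\begin{lemma}\label{lem:stationary}
If $P^p=F^p$ on $H^n(X\setminus D)$ for all $p\ge1$, then $D$ is stationary. In particular, smooth members of $\Lambda$ are stationary.
\end{lemma}

\begin{proof}
Let $(X_\epsilon,D_\epsilon)$ be a first-order deformation with Kodaira--Spencer class $\theta$. Let $\zeta\in T(D)^\perp_\CC$ have type $(p,q)$. We must show that $\theta\zeta\in T(D)^\perp_\CC$, and we may assume $p\ge1$.

The Poincar\'e lemma identifies the relative de Rham cohomology groups of $X_\epsilon$ and $X_\epsilon\setminus D_\epsilon$ with $H^n(X,\CC)[\epsilon]$ and $H^n(X\setminus D,\CC)[\epsilon]$, compatibly with restriction. Lift $\zeta$ to a class
\[
\zeta+\epsilon\zeta'\in\HH^n\bigl(\Omega^{\ge p}_{X_\epsilon/\CC[\epsilon]}\bigr).
\]
By Griffiths' formula for the derivative of the period map, the $(p-1,q+1)$-component of $\zeta'$ is $\pm\theta\zeta$.

Let $\cP^p_\epsilon$ be the analogue of $\cP^p$ for $(X_\epsilon,D_\epsilon)$. There is an exact sequence
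\[
0\to\cP^p\xrightarrow{\ \epsilon\ }\cP^p_\epsilon\to\cP^p\to0 .
\]
By Lemma \ref{lem:pole}, the image of $\zeta+\epsilon\zeta'$ in $\HH^n(\cP^p_\epsilon)$ vanishes in the right-hand term, so it comes from the left-hand term. Thus $\zeta'|_{X\setminus D}$ lies in $P^p=F^p$. Restriction to $X\setminus D$ is strict for the Hodge filtration, so $\zeta'\in F^pH^n(X)+T(D)^\perp_\CC$. As $T(D)^\perp$ is a Hodge substructure, it contains the $(p-1,q+1)$-component of $\zeta'$.
\end{proof}

\begin{proposition}\label{prop:degen}
Let $B$ be a smooth connected algebraic curve, let $o\in B$, and let $B\to\Lambda$ be a morphism sending $B\setminus\{o\}$ into $U$. Suppose that $\cH|_{B\setminus\{o\}}$ has a local subsystem $\WW$, with trivial determinant, that agrees with $\spe H(D_o)$ near $o$. Then:
\begin{enumerate}
\item $\WW_b$ is a mixed Hodge substructure of $H(D_b)$ for every $b\neq o$;
\item $D_o$ is stationary.
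\end{enumerate}
\end{proposition}

\begin{proof}
Let $r=\dim H(D_o)$, which is the rank of $\WW$ by Lemma \ref{lem:injective}. Both claims are trivial if $r=0$, so assume $r\ge1$.

(1) Let $Z\subset X^r\times B$ be the set of $(x_1,\dots,x_r,b)$ with some $x_i\in D_b$. The fibers of its complement over $B$ are smooth and affine of dimension $nr$, so they have no compactly supported cohomology below degree $nr$. The Leray spectral sequence and the K\"unneth formula give
\[
H^0(B,\cH^{\otimes r})=H^{nr}(X^r\times B,Z).
\]
This space thus carries a mixed Hodge structure, and its evaluation map to $H(D_b)^{\otimes r}$ is a morphism of mixed Hodge structures for every $b\in B$. Evaluation at $o$ is injective, since a section vanishing at $o$ vanishes near $o$ and hence everywhere.

By hypothesis, a generator of the substructure $\ext^rH(D_o)\subset H(D_o)^{\otimes r}$ extends to a global section $w$ that generates $\ext^r\WW$ on $B\setminus\{o\}$. The line $\QQ w$ is the preimage of $\ext^rH(D_o)$, so it is a substructure. Evaluating at $b\ne o$, we find that $\ext^r\WW_b$ is a substructure of $\ext^rH(D_b)$, and that
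\begin{equation}\label{eq:det}
\ext^r\WW_b\cong\ext^rH(D_o)
\end{equation}
as Hodge structures. Now (1) follows, because $\WW_b$ is the kernel of the morphism
\[
H(D_b)\to\Hom\bigl(\ext^r\WW_b,\ext^{r+1}H(D_b)\bigr).
\]

(2) For $b\neq o$ near $o$, the transpose of $\spe$ is a surjection $H^n(X\setminus D_b)\to H^n(X\setminus D_o)$. Let $F_b^p$ be the image of the Hodge filtration. By (1), it is the Hodge filtration of $\WW_b^\vee(-n)$. Write $F^p$ and $P^p$ for the Hodge and pole order filtrations of $H^n(X\setminus D_o)$ itself. Then \eqref{eq:det} says that
\begin{equation}\label{eq:sum}
\sum_{p\ge1}\dim F_b^p=\sum_{p\ge1}\dim F^p .
\end{equation}

We claim that every element of $P^p$ is a limit of elements of $F_b^p$ as $b\to o$. Shrink $B$ so that it is affine, $o$ is a principal divisor, and $B\to\Lambda$ lifts to $V\setminus\{0\}$. Let $\cP_B^p$ be the relative version of $\cP^p$ on $X\times B$. Its term in degree $i$ is the pullback of $\Omega_X^i\otimes L^{i-p+1}$, which has $H^j=0$ for $i+j>n$ by Akizuki--Nakano vanishing. Hence $\HH^{n+1}(\cP_B^p)=0$, and $\HH^n(\cP^p_B)$ surjects onto the corresponding group for the fiber at $o$.

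As the complement of the divisor in $X\times B$ is affine, the de Rham class of an element of $\HH^n(\cP^p_B)$ is represented by a regular relative $n$-form. On the fiber at $b\neq o$ this form lies in the $p$th step of the pole order filtration, which is the Hodge filtration because $D_b$ is smooth. Its periods over cycles in $X\setminus D_o$ are continuous in $b$. This proves the claim.

The claim and Lemma \ref{lem:pole} give $\dim F^p\le\dim P^p\le\dim F^p_b$ for $b$ near $o$. By \eqref{eq:sum} we get $F^p=P^p$ for all $p\ge1$, and Lemma \ref{lem:stationary} applies.
\end{proof}

\section{A criterion for arithmetic hyperbolicity}

\begin{theorem}\label{thm:criterion}
Let $X$ be a smooth projective variety of dimension $n\ge1$ over $k$, and let $\Lambda$ be a linear system of ample divisors on $X$. Suppose that a nonzero class $\alpha\in H^n(X,\CC)$ lies in $T(D)_\CC$ for every stationary $D\in\Lambda(\CC)$. Then the open set $U\subset\Lambda$ of smooth members is arithmetically hyperbolic.
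\end{theorem}

We keep the notation of Section \ref{sec:degen}. Let $\bar Y$ be a smooth projective variety of positive dimension, and let $\phi\colon\bar Y\to\Lambda$ be generically finite onto its image. Assume that $Y=\phi^{-1}(U)$ is the complement of a simple normal crossings divisor, and fix $y_0\in Y(\CC)$.

For each boundary component $E$, choose a dense Zariski open set $E^\circ\subset E$ that meets no other component and on which $\dim H(D_z)$ is constant. For $z\in E^\circ(\CC)$, the spaces $\spe H(D_z)$ form a constant subsystem $W_z$ of $\cH|_Y$ near $z$. By Lemma \ref{lem:injective}, we have $W_{z'}=W_z$ for $z'\in E^\circ$ close to $z$.

Let $\mathcal W_E$ be the set of all subspaces of $H(D_{y_0})$ obtained by transporting some $W_z$ along a path in $Y$. This set is stable under $\pi_1(Y,y_0)$. We call $E$ \emph{inert} if $\mathcal W_E$ is finite.

\begin{lemma}\label{lem:split}
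A boundary component $E$ that is not inert splits.
\end{lemma}

\begin{proof}
Take $q$ distinct elements of $\mathcal W_E$ and intersect them with the lattice $H_\ZZ\subset H(D_{y_0})$ of integral classes. For a large prime $\ell$, the resulting subspaces of $H_\ZZ/\ell$ are distinct, as one sees from Pl\"ucker coordinates. Let $Y'\to Y$ be the Galois cover defined by the kernel of the monodromy on $H_\ZZ/\ell$.

Let $z'\in\bar Y'$ lie over $z\in E^\circ$. By normality, $z'$ has small neighborhoods whose intersection with $Y'$ is connected. So $W_z$ determines a subspace of $H_\ZZ/\ell$ attached to $z'$. This subspace is a locally constant function of $z'\in\pi^{-1}(E^\circ)$. Lifting paths shows that the function takes each of our $q$ values. Hence $\pi^{-1}(E)$ has at least $q$ irreducible components.
\end{proof}

Let $\WW_{y_0}\subset H(D_{y_0})$ be the intersection of all elements of $\mathcal W_E$, for all inert $E$. It is monodromy invariant, so it defines a local subsystem $\WW\subset\cH|_Y$.

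\begin{lemma}\label{lem:nonzero}
Under the hypothesis of Theorem \ref{thm:criterion}, we have $\WW\neq0$.
\end{lemma}

\begin{proof}
Let $E$ be inert, and let $W\in\mathcal W_E$ be transported from $z\in E^\circ$. The stabilizer of $W$ has finite index in $\pi_1(Y,y_0)$ and preserves a lattice in $W$. So on some pointed finite \'etale cover $(Y',y_0')$, the space $W$ spreads out to a local system with trivial determinant. This local system equals $W_z$ near some point $z'\in\bar Y'$ over $z$.

Join $y_0'$ to $z'$ by an irreducible curve in $\bar Y'$. Normalize it, and delete all its boundary points except one over $z'$. Proposition \ref{prop:degen} shows that $W$ is a mixed Hodge substructure of $H(D_{y_0})$ and that $D_z$ is stationary. The image of $W$ in $H^n(X)$ is $T(D_z)$, so the image of $W_\CC$ contains $\alpha$. The same holds for $H(D_{y_0})$ itself, as $D_{y_0}$ is smooth and hence stationary.

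The kernel of $H(D_{y_0})\to H^n(X)$ is a quotient of $H^{n-1}(D_{y_0})$, so it is pure of weight $n-1$. Thus the image of a substructure is its graded piece of weight $n$. Taking this graded piece is an exact functor, so it commutes with finite intersections. Therefore $\alpha$ lies in the image of $\WW_{y_0}\otimes\CC$.
\end{proof}

\begin{lemma}\label{lem:big}
If $\WW\ne0$, then the sum $G$ of the boundary components that are not inert is big.
\end{lemma}

\begin{proof}
Let $s_0\in V$ define $D_{y_0}$. Choose $a\ge1$ and $\sigma\in H^0(\omega_X\otimes L^a)$ such that $\sigma/s_0^a$ has a nonzero period over a cycle in $\WW_{y_0}$. For $j\ge0$ and variable $s\in V$, consider the forms
\[
\eta_j=\frac{\sigma\,s_0^j}{s^{a+j}} .
\]
They all equal $\sigma/s_0^a$ at $s=s_0$.

The spaces $H^n(X\setminus D_y,\CC)$ form an algebraic vector bundle on $U$, whose Gauss--Manin connection $\nabla$ has regular singularities \cite{De70}. The class of $\eta_j$ is a section of the pullback of this bundle to the cone over $U$, homogeneous of degree $-a-j$. Differentiating in the constant direction $s_0$ gives
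\[
\nabla_{s_0}\eta_j=-(a+j)\,\eta_{j+1}.
\]
Choose a nonconstant form $\Delta$ on $V$ with $\Delta(s_0)\neq0$, such that $\{\Delta\neq0\}$ lies in $U$ and the bundle has an algebraic frame there. For some $c\ge1$, the coordinates of $\eta_0$ and the matrix of $\nabla_{s_0}$ in this frame lie in $\Delta^{-c}\CC[V]$. By induction,
\begin{equation}\label{eq:growth}
\text{the coordinates of $\eta_j$ lie in $\Delta^{-c(j+1)}\CC[V]$.}
\end{equation}

Let $\cQ$ be Deligne's canonical extension of $\WW^\vee\otimes\cO_Y$ to $\bar Y$, and let $\Pi$ be the pullback of the hyperplane class of $\Lambda$. Integration over the cycles in $\WW$ is a horizontal map from the pulled-back Gauss--Manin bundle to $\cQ|_Y$. It is algebraic, because both connections are regular \cite{De70}. So $\eta_j$ defines a rational section of $\cQ(-(a+j)\Pi)$ that is regular on $Y$ and nonzero at $y_0$. By \eqref{eq:growth}, its pole order along each boundary component is at most $C(j+1)$, for an integer $C\ge1$ independent of $j$.

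Now let $E$ be inert and $z\in E^\circ$. Near $z$ we have $\WW\subset W_z$, so $\WW$ has a basis of fixed cycles in $X\setminus D_z$. The dual basis is a frame of $\cQ$ at $z$. The periods of $\eta_j$ over these cycles are holomorphic at $z$, so our section has no pole along $E$. Thus
\[
H^0\bigl(\bar Y,\cQ(C(j+1)G-(a+j)\Pi)\bigr)\neq0\qquad\text{for all }j\ge0 .
\]
Embed $\cQ$ in a direct sum of copies of $\cO(A)$, for some divisor $A$. Then $C(j+1)G$ is linearly equivalent to the sum of $(a+j)\Pi-A$ and an effective divisor. Since $\Pi$ is big, so is $(a+j)\Pi-A$ for large $j$. Hence $G$ is big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose that $U$ has an infinite set of integral points over some number field. Take a positive-dimensional component of its Zariski closure in $\Lambda$. This component is geometrically irreducible, since its rational points are dense. A log resolution of it gives $\phi\colon\bar Y\to\Lambda$ as above, and $Y$ has a dense set of integral points by (I3). By Lemmas \ref{lem:split}, \ref{lem:nonzero} and \ref{lem:big}, a sum of split boundary components is big. This contradicts Proposition \ref{prop:dioph}.
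\end{proof}

\begin{remark}\label{rem:forms}
Multiplication by $s$ is injective on $H^0(\omega_X)$. By Lemma \ref{lem:pole}, the space $T(D)^\perp$ therefore has no part of type $(n,0)$ or $(0,n)$. So any nonzero holomorphic $n$-form can serve as $\alpha$. In particular, let $X$ be the normalization of a nondegenerate curve $C\subset\PP^N$ of positive genus, and assume that $X\to C$ is unramified. For the system of hyperplanes we have $U=\check\PP^N\setminus C^*$ by \cite[\S4]{CGMP}, and we recover the main theorem of that paper.
\end{remark}

\section{Jacobian rings of Fano complete intersections}

Let $X\subset\PP^N_\CC$ be a smooth complete intersection of dimension $n\ge1$. Let its equations $F_1,\dots,F_r$ have degrees $2\le d_1\le\dots\le d_r=d$. Then $\omega_X=\cO_X(-\iota)$, where
\[
\iota=n+1-\sum_i(d_i-1).
\]
Put $\Phi=\sum u_iF_i$ and define the \emph{Jacobian ring}
\[
R=\CC[x_0,\dots,x_N,u_1,\dots,u_r]\big/\bigl(F_i,\ \partial\Phi/\partial x_j\bigr).
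\]
It is bigraded by $\deg x_j=(0,1)$ and $\deg u_i=(1,-d_i)$. We write
\[
A_m=R_{0,m}=H^0(\cO_X(m)),\qquad B_q=R_{q,-qd},\qquad M^q_m=R_{q,m-\iota}.
\]
Thus $B_q$ is the space of forms of degree $q$ in those $u_i$ for which $d_i=d$.

\subsection{Cohomological description}

The next lemma is essentially known; compare \cite{Te,Ko}. We include a proof because we need all twists. Let $\cN=\bigoplus\cO_X(d_i)$ be the normal bundle. An element of $R_{1,j}$ is represented by a section of $\cN(j)$, so it has a class in $H^1(T_X(j))$. For $\theta\in R_{1,0}$ this is, up to sign, the Kodaira--Spencer class of the deformation $\Phi+\epsilon\theta$.

\begin{lemma}\label{lem:jac}\leavevmode
\begin{enumerate}
\item Let $p+q<n$. Then $H^q(\Omega_X^p(m))=0$ if $q>0$ and either $m\ne0$ or $p\neq q$. It also vanishes if $q=0<p$ and $m\le p$.
\item For $0<q<n$, there are isomorphisms $M^q_m\cong H^q(\Omega_X^{n-q}(m))$ for $m\ne0$, and $M_0^q\cong H^{n-q,q}_\prim(X)$. They respect multiplication by $A_j$. Up to nonzero constants, they turn multiplication by elements of $R_{1,j}$ into contraction with their classes.
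\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cV=\cO_X(1)^{N+1}$, and let $\cT$ be the kernel of the Jacobian map $\cV\to\cN$. It is an extension of $T_X$ by $\cO_X$, with determinant $\cO_X(\iota)$. There are exact sequences
\begin{gather}
0\to\ext^q\cT\to\ext^q\cV\to\ext^{q-1}\cV\otimes\cN\to\dots\to\Sym^q\cN\to0,\label{eq:res}\\
0\to\Omega_X^p(m)\to(\ext^p\cT^\vee)(m)\to\Omega_X^{p-1}(m)\to0.\label{eq:euler}
\end{gather}
The middle term of \eqref{eq:euler} is the sheaf of $p$-forms of weight $m$ on the punctured cone over $X$, and the surjection is contraction with the Euler field. For $m\ne0$, Cartan's formula shows that exterior differentiation, divided by $m$, splits \eqref{eq:euler} as a sequence of sheaves of vector spaces. For $m=0$, the connecting maps are cup product with the hyperplane class, up to a nonzero constant. Recall also that $H^i(\cO_X(m))=0$ for $0<i<n$.

(1) The dual of \eqref{eq:res} is a left resolution of $\ext^p\cT^\vee$, of length $p$, by sums of line bundles $\cO_X(j)$. Hence $H^q((\ext^p\cT^\vee)(m))=0$ for $0<q<n-p$. This gives the first claim for $m\ne0$. For $m=0$ it is the Lefschetz hyperplane theorem.

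For $p<n$, the same resolution shows that the sections of $(\ext^p\cT^\vee)(m)$ lift to $(\ext^p\cV^\vee)(m)$. They therefore vanish if $m<p$. If $m=p$, they are forms with constant coefficients. Such a form is closed, so by Cartan's formula it is zero if its contraction with the Euler field is zero.

(2) By \eqref{eq:res}, the group $H^q((\ext^q\cT)(m-\iota))$ is the cokernel of the last map on twisted global sections, and this cokernel is $M^q_m$. Up to a constant, the isomorphism is cup product with the $q$th power of the extension class in $H^1(\cN^\vee\otimes\cT)$. It is therefore compatible with products.

Compose it with the map induced by $(\ext^q\cT)(-\iota)\to\ext^qT_X\otimes\omega_X=\Omega_X^{n-q}$. This is the surjection in \eqref{eq:euler} for $p=n-q+1$. If $m\neq0$, the composite is surjective, and its kernel $H^q(\Omega_X^{n-q+1}(m))$ vanishes by (1) and Serre duality. If $m=0$, the composite is injective by the hard Lefschetz theorem, and its image is the primitive part.
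\end{proof}

For $0<q<n$, Serre duality now gives a perfect pairing between $M^q_m$ and $M^{n-q}_{-m}$. Multiplication by an element of $A_j$ or $R_{1,j}$ is self-adjoint for these pairings, up to a nonzero constant.

\subsection{Endomorphisms}

For the rest of this section assume that $X$ is Fano and not a quadric, so that $1\le\iota\le n-1$. Put
\[
\kappa=\lceil\iota/d\rceil\ge1,\qquad c=\kappa d-\iota\ge0,
\]
and assume that $2\kappa<n$. Then $M^\kappa_{-c}=B_\kappa$, the integers $\kappa$ and $\kappa+1$ lie strictly between $0$ and $n$, and
\begin{equation}\label{eq:numer}
2(n-\kappa-1)\ge n-1\ge\iota .
\end{equation}

\begin{lemma}\label{lem:koszul}\leavevmode
\begin{enumerate}
\item No nonzero element of $M^\kappa_m$ with $m\le0$, or of $M^{\kappa+1}_m$ with $m<0$, is annihilated by $A_1$.
\item No nonzero element of $M_1^\kappa$ is annihilated by $R_{1,-1}$.
\item For $m\le0$, the Koszul complex
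\[
M^\kappa_{m-1}\to\Hom(A_1,M^\kappa_m)\to\Hom(\ext^2A_1,M^\kappa_{m+1})
\]
is exact in the middle.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A monomial in $M^{n-q}_{-m}$ has degree at least $2(n-q)-\iota-m$ in $x$. In the stated cases this is positive, by \eqref{eq:numer}. So $M^{n-q}_{-m}=A_1M^{n-q}_{-m-1}$, and the claim follows by duality.

(2) A monomial in $M^{n-\kappa}_{-1}$ is divisible by some $u_i$. Its degree in $x$ is then at least $d_i+2(n-\kappa-1)-\iota-1\ge d_i-1$. So $M_{-1}^{n-\kappa}=R_{1,-1}M_0^{n-\kappa-1}$, and we conclude by duality again.

(3) Let $\mathcal G=\Omega_X^{n-\kappa}$. Since $2\kappa\ne n$, we have $M^\kappa_j=H^\kappa(\mathcal G(j))$ for all $j$. The Koszul complex of sheaves with terms
\[
K^i=\ext^iA_1^\vee\otimes\mathcal G(m-1+i),\qquad i\ge0,
\]
is exact. Breaking it into short exact sequences, we see that it suffices to prove $H^{\kappa-j}(K^{j+2})=0$ for $1\le j\le\kappa$. This follows from Lemma \ref{lem:jac}(1). For $j=\kappa$, note that the twist is $m+\kappa+1\le n-\kappa$.
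\end{proof}

\begin{proposition}\label{prop:scalar}
The subspace $A_cB_\kappa\subset M^\kappa_0=H^{n-\kappa,\kappa}(X)$ is nonzero. If an endomorphism $\psi$ of the Hodge structure $H^n_\prim(X)$ commutes with the action of $R_{1,0}$, then $\psi$ acts on $A_cB_\kappa$ as a scalar.
\end{proposition}

\begin{proof}
The first claim follows by repeated use of Lemma \ref{lem:koszul}(1).

Let $\psi_0$ be the restriction of $\psi$ to $M^\kappa_0$. For $x,y\in A_1$, $g\in M^\kappa_{-1}$ and $h\in R_{1,-1}$, we have
\[
hx\,\psi_0(yg)=\psi(hxyg)=hy\,\psi_0(xg).
\]
By Lemma \ref{lem:koszul}(2), the following identity therefore holds for $m=0$:
\begin{equation}\label{eq:sym}
x\,\psi_m(yg)=y\,\psi_m(xg)\qquad(x,y\in A_1,\ g\in M^\kappa_{m-1}).
\end{equation}
Suppose that $m\le0$ and that an endomorphism $\psi_m$ of $M^\kappa_m$ satisfies \eqref{eq:sym}. By parts (1) and (3) of Lemma \ref{lem:koszul}, there is a unique endomorphism $\psi_{m-1}$ of $M^\kappa_{m-1}$ with $\psi_m(xg)=x\,\psi_{m-1}(g)$. It again satisfies \eqref{eq:sym}, since both sides equal $\psi_m(xyg)$. Descending to $m=-c$, we obtain an endomorphism $\beta$ of $B_\kappa$ such that
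\[
\psi(fg)=f\beta(g)\qquad(f\in A_c,\ g\in B_\kappa).
\]

It remains to show that $\beta$ is a scalar. This is clear if $\dim B_1=1$, so assume $\dim B_1\ge2$. For $u,u'\in B_1$, $g\in B_{\kappa-1}$, $f\in A_c$ and $h\in A_d$, the elements $hu$ and $hu'$ lie in $R_{1,0}$. Hence
\[
hf\,u\,\beta(u'g)=\psi(hf\,uu'g)=hf\,u'\beta(ug)
\]
in $M_0^{\kappa+1}$. By Lemma \ref{lem:koszul}(1), we get $u\,\beta(u'g)=u'\beta(ug)$ in $B_{\kappa+1}$. This is an identity of polynomials. It shows that the rational function $\beta(\mu)/\mu$ is the same for all monomials $\mu\in B_\kappa$. Its denominator divides every such monomial, and it has degree zero, so it is constant.
\end{proof}

\begin{proposition}\label{prop:fano}
Let $1\le e\le\max(1,d-2)$. Then $A_cB_\kappa\subset T(D)_\CC$ for every stationary $D\in|\cO_X(e)|$.
\end{proposition}

\begin{proof}
Let $D$ be defined by $s\in A_e$. By the Hodge--Riemann relations,
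\[
H^n_\prim(X)=T(D)\oplus\bigl(T(D)^\perp\cap H^n_\prim(X)\bigr).
\]
Let $\psi$ be the projector onto the second summand. A polynomial representing $s$ extends $D$ to each deformation $\Phi+\epsilon\theta$. As $D$ is stationary, $R_{1,0}$ preserves both summands and so commutes with $\psi$. By Proposition \ref{prop:scalar}, $\psi$ acts on $A_cB_\kappa$ as $0$ or $1$. In the first case we are done.

Suppose that it acts as $1$. Lemma \ref{lem:pole} then gives $sA_cB_\kappa=0$ in $M^\kappa_e$. Multiplying by $B_1$, we get $sA_cB_{\kappa+1}=0$ in $M^{\kappa+1}_{e-d}$. Since $e<d$, Lemma \ref{lem:koszul}(1) yields
\begin{equation}\label{eq:kill}
sB_{\kappa+1}=0\quad\text{in }R_{\kappa+1,\,e-(\kappa+1)d}.
\end{equation}

Assume first that $e\le d-2$. A nonzero multiple of $\partial\Phi/\partial x_j$ of first degree $\kappa+1$ has second degree at least $-1-\kappa d$, which exceeds $e-(\kappa+1)d$. So the only relations in the bidegree of \eqref{eq:kill} are the multiples of the $F_i$. This forces $s=0$ in $A_e$, a contradiction.

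The remaining case is $d=2$ and $e=1$, and here $r\ge2$. Let $Q(u)$ be the Hessian matrix of $\Phi$ with respect to $x$. Its determinant is nonzero, since a general quadric containing $X$ is smooth by Bertini's theorem. Regard $s$ as a column vector. Then \eqref{eq:kill} says that $g(u)Q(u)^{-1}s$ has polynomial entries for every form $g$ of degree $\kappa+1$. So $Q(u)^{-1}s$ is regular on $\mathbb A^r\setminus\{0\}$, and hence polynomial. As it is homogeneous of degree $-1$, it vanishes. Thus $s=0$, again a contradiction.
\end{proof}

\section{Arithmetic hyperbolicity via complete intersections}

Intersections of two quadrics of even dimension do not satisfy $2\kappa<n$. We treat them first, by a direct argument close in spirit to \cite{CGMP}.

\begin{lemma}\label{lem:twoquadrics}
Let $X\subset\PP^N$ be a smooth complete intersection of two quadrics over $k$, with $N\ge4$ even. Then $\check\PP^N\setminus X^*$ is arithmetically hyperbolic.
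\end{lemma}

\begin{proof}
Two quadrics meet in a smooth subvariety of codimension two exactly when the determinant of their pencil is a squarefree binary form, and they can then be diagonalized simultaneously \cite[Prop.~2.1]{Re}. After enlarging $k$, we may assume that $X$ is given by $\sum x_i^2=\sum\lambda_ix_i^2=0$, with the $\lambda_i$ distinct. On the hyperplane $\sum a_ix_i=0$, the determinant of the pencil is a nonzero multiple of
\[
f_a(t,w)=\sum_{i=0}^N a_i^2\prod_{j\ne i}(t-\lambda_jw).
\]
Enlarging $k$ again, we have $f_a(\lambda_i,1)=c_i^2a_i^2$ with constants $c_i\in k^\times$. Choose $S$ so that $\cO_{k,S}$ is a principal ideal domain containing the $\lambda_i$, in which $2$ and the differences $\lambda_i-\lambda_j$ are units. The integral points are then represented by vectors $a\in\cO_{k,S}^{N+1}$ for which $f_a$ has unit discriminant.

By Birch and Merriman \cite{BM}, binary forms of degree $N$ over $\cO_{k,S}$ with unit discriminant fall into finitely many orbits under $\mathrm{GL}_2(\cO_{k,S})\times\cO_{k,S}^\times$. There are also finitely many units modulo squares. So it suffices to consider those $a$ with $f_a=\varepsilon^2f\circ g$, where $f$ is fixed, $\varepsilon$ is a unit and $g\in\mathrm{GL}_2(\cO_{k,S})$.

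The curve $C\colon y^2=f(t,w)$ has genus $N/2-1$ and good reduction outside $S$. It contains the $k$-points
\[
p_i=\bigl(g(\lambda_i,1),\ c_ia_i/\varepsilon\bigr),
\]
whose images in $\PP^1$ remain distinct modulo every prime outside $S$. We claim that the $p_i$ lie in a finite set. For $N\ge6$ this is Faltings' theorem \cite{Fa83}. For $N=4$, let $p\mapsto\bar p$ be the involution $y\mapsto-y$. For $i\ne j$, the classes $p_i-p_j$ and $p_i-\bar p_j$ are integral points of the Jacobian of $C$ minus its origin. By Siegel's theorem they lie in a finite set. Hence so does $p_j-\bar p_j$, and so does $p_j$.

The points $p_0,p_1,p_2$ determine $g$ up to a scalar. They therefore determine $f_a$ up to a scalar, and $a$ up to a scalar and signs.
\end{proof}

\begin{theorem}\label{thm:ci}
Let $X\subsetneq\PP^N$ be a smooth complete intersection of dimension $n\ge1$ over $k$, with degrees $2\le d_1\le\dots\le d_r=d$.
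\begin{enumerate}
\item Suppose that $X$ is not a quadric. Let $e\ge1$, with $e\le\max(1,d-2)$ if $X$ is Fano. Then the variety of smooth members of $|\cO_X(e)|$ is arithmetically hyperbolic.
\item The variety $\check\PP^N\setminus X^*$ is arithmetically hyperbolic if and only if $X$ is not a quadric.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) If $\iota\le0$, then $H^0(\omega_X)\ne0$, and Theorem \ref{thm:criterion} applies by Remark \ref{rem:forms}. If $\iota>0$ and $2\kappa<n$, it applies by Propositions \ref{prop:scalar} and \ref{prop:fano}, with $\alpha$ any nonzero element of $A_cB_\kappa$.

Suppose that $\iota>0$ and $2\kappa\ge n$. If $d=2$, then $\kappa=\lceil(n+1-r)/2\rceil$ with $r\ge2$. This forces $r=2$ and $n$ even. Also $e=1$, so Lemma \ref{lem:twoquadrics} applies.

If $d\ge3$, then $1\le\iota\le n-1$ gives $n\ge2$ and $\kappa\le(n+1)/3$. Hence $n=2$ and $\iota=1$. So $X$ is a cubic surface $F=0$, and $e=1$. Consider the smooth cubic threefold $X'\colon x_4^3=F(x_0,\dots,x_3)$, for which (1) has already been proved. A linear form in $x_0,\dots,x_3$ cuts out a smooth section of $X$ exactly when it cuts out a smooth section of $X'$. Thus $\check\PP^3\setminus X^*$ is a closed subvariety of $\check\PP^4\setminus(X')^*$, and is arithmetically hyperbolic.

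(2) Since $X$ is smooth and linearly normal, $\check\PP^N\setminus X^*$ is the variety of smooth members of $|\cO_X(1)|$. So (1) gives one implication. If $X$ is a quadric, then so is $X^*$. A general line then meets $\check\PP^N\setminus X^*$ in a form of $\mathbb G_m$, which has infinitely many integral points over a suitable ring of $S$-integers.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} N.~T. Achenjang and J.~S. Morrow, \emph{Integral points on varieties with infinite \'etale fundamental group}, Int. Math. Res. Not. (2024); arXiv:2212.06210.

\bibitem{An} Y. Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties}, Math. Ann. \textbf{305} (1996).

\bibitem{Au} P. Autissier, \emph{G\'eom\'etrie, points entiers et courbes enti\`eres}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem{BM} B.~J. Birch and J.~R. Merriman, \emph{Finiteness theorems for binary forms with given discriminant}, Proc. London Math. Soc. \textbf{24} (1972).

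\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{CGMP} R.~C. Chen, N. Garcia-Fritz, S. Mathur and H. Pasten, \emph{Towards Lang--Vojta via degeneration}, arXiv:2602.06956.

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{A subspace theorem approach to integral points on curves}, C. R. Math. Acad. Sci. Paris \textbf{334} (2002).

\bibitem{De70} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{De} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES \textbf{40} (1971) and \textbf{44} (1974).

\bibitem{DD} P. Deligne and A. Dimca, \emph{Filtrations de Hodge et par l'ordre du p\^ole pour les hypersurfaces singuli\`eres}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{23} (1990).

\bibitem{DG} R. Donagi and M. Green, \emph{A new proof of the symmetrizer lemma and a stronger weak Torelli theorem for projective hypersurfaces}, J. Differential Geom. \textbf{20} (1984).

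\bibitem{Fa83} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).

\bibitem{Fa02} G. Faltings, \emph{A new application of Diophantine approximations}, in: A panorama of number theory or the view from Baker's garden, Cambridge University Press, 2002.

\bibitem{JL} A. Javanpeykar and D. Loughran, \emph{Complete intersections: moduli, Torelli, and good reduction}, Math. Ann. \textbf{368} (2017).

\bibitem{Ko} K. Konno, \emph{On the variational Torelli problem for complete intersections}, Compositio Math. \textbf{78} (1991).

\bibitem{LS} B. Lawrence and W. Sawin, \emph{The Shafarevich conjecture for hypersurfaces in abelian varieties}, arXiv:2004.09046.

\bibitem{LV} B. Lawrence and A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. \textbf{221} (2020).

\bibitem{Le} A. Levin, \emph{Generalizations of Siegel's and Picard's theorems}, Ann. of Math. \textbf{170} (2009).

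\bibitem{MP} M. Musta\c t\u a and M. Popa, \emph{Hodge ideals}, Mem. Amer. Math. Soc. \textbf{262} (2019).

\bibitem{Re} M. Reid, \emph{The complete intersection of two or more quadrics}, Ph.D. thesis, Cambridge, 1972.

\bibitem{RV} M. Ru and P. Vojta, \emph{A birational Nevanlinna constant and its consequences}, Amer. J. Math. \textbf{142} (2020).

\bibitem{Sa} M. Saito, \emph{On $b$-function, spectrum and rational singularity}, Math. Ann. \textbf{295} (1993).

\bibitem{Te} T. Terasoma, \emph{Infinitesimal variation of Hodge structures and the weak global Torelli theorem for complete intersections}, Ann. of Math. \textbf{132} (1990).

\bibitem{Vo} P. Vojta, \emph{Diophantine approximations and value distribution theory}, Lecture Notes in Math. 1239, Springer, 1987.

\end{thebibliography}

\end{document}
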